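# Uniform hyperbolicity on periodic orbits and SRB measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a $C^\infty$ area-contracting diffeomorphism that maps a disc into its interior and has no saddle connection. We prove that if the top Lyapunov exponents of its periodic orbits have a positive lower bound, then $f$ has an SRB measure. No domination, small Jacobian or non-degeneracy of tangencies is assumed. In particular, every dissipative Hénon map with a trapping disc has a sink, an SRB measure, or periodic orbits with exponent arbitrarily close to zero. The result follows from a criterion valid in any dimension and in finite smoothness.

## 1. Introduction

Crovisier and Pujals [CP] define a critical set for surface diffeomorphisms. For mildly and sufficiently dissipative maps of the disc, they show that its non-recurrence leaves only finitely many nontrivial homoclinic classes. They end by asking whether a two-dimensional Collet–Eckmann condition yields SRB measures, as it does in dimension one.

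In dimension one this condition has a form that does not mention critical points. For a point $p$ of period $k$, put
$$\lambda(p)=\tfrac1k\log\big(\text{spectral radius of }Df^k(p)\big).$$
A map is *uniformly hyperbolic on periodic orbits* if $\inf_p\lambda(p)>0$. We answer the question of [CP] for this form of the condition.

### Previously known results

For S-unimodal maps, Nowicki and Sands [NS] proved that uniform hyperbolicity on periodic orbits is equivalent to the Collet–Eckmann condition. For rational maps it is equivalent to the topological Collet–Eckmann condition [PRS]. For topologically exact smooth interval maps with non-flat critical points, Rivera-Letelier [RL] proved it equivalent to the existence of an exponentially mixing absolutely continuous invariant probability.

For surface diffeomorphisms without a dominated splitting, the main existence theorems are of two kinds.

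* **Constructions.** SRB measures exist for selected parameters of Hénon-like maps with very small Jacobian [BC, BY, WY]. For the strongly regular parameters, which have positive measure, Berger [Be] proved that all invariant measures have a uniformly positive exponent.
* **Criteria.** An SRB measure exists if a set of positive volume, or positive leaf volume, consists of suitably hyperbolic orbits [CLP, BO]. For $C^\infty$ surface diffeomorphisms, a positive upper exponent on a set of positive area suffices (Burguet [Bu]; see also [BCS3], and [BOB] in higher dimension). So does a sequence of ergodic measures with entropy bounded away from zero and unstable dimension tending to one [BCS2].

These criteria assume expansion on a set that is large in measure or dimension. To my knowledge, no criterion in terms of periodic multipliers was known in this setting.

### New results

We use the following terms.

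* A *sink* is a periodic point with $\lambda(p)<0$. A *saddle* is a hyperbolic periodic point with one-dimensional unstable manifold.
* The *unstable branches* of a saddle $p$ are the two halves of $W^u(p)\setminus\{p\}$. On a surface, stable branches are defined likewise. We write $\Lambda_\Gamma$ for the closure of the orbit of a branch $\Gamma$.
* A *saddle connection* is an unstable branch that is also a stable branch.
* An *SRB measure* is an invariant probability with a positive exponent almost everywhere and absolutely continuous conditional measures on unstable manifolds.

The SRB measures found below are ergodic and hyperbolic, so their basins have positive volume [PS].

**Theorem A.** *Let $f$ be a $C^\infty$ diffeomorphism of $\mathbb R^2$. Let $D$ be a closed topological disc with $f(D)\subset\operatorname{int}D$ and $|\det Df|<1$ on $D$. Suppose that $D$ contains no saddle connection.*

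1. *If $\inf\lambda(p)>0$ over the periodic points of $D$, then $D$ carries an ergodic SRB measure.*
2. *More generally, suppose that $\inf\lambda(p)>0$ over the periodic points of $D$ that are not sinks. Then for every unstable branch $\Gamma\subset D$, either $\Gamma$ meets the basin of a sink or $\Lambda_\Gamma$ carries an ergodic SRB measure.*

Kupka–Smale maps and mildly dissipative maps have no saddle connections. By Ushiki's theorem [Us], neither does a diffeomorphism of $\mathbb R^2$ that extends to a holomorphic automorphism of $\mathbb C^2$. This gives the following.

**Corollary B.** *Suppose that the Hénon map $(x,y)\mapsto(1-ax^2+y,\,bx)$, with $0<|b|<1$, sends a closed disc into its interior. Then it has a sink, or an SRB measure, or periodic points $p_n$ with $0\le\lambda(p_n)\to0$.*

This applies to the classical parameters $a=1.4$, $b=0.3$ [He], although it does not decide which alternative holds there.

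Call an unstable branch *free* if it has no transverse intersection with the stable manifold of any saddle.

**Theorem C.** *Let $f$ be a $C^r$ diffeomorphism of a manifold $M$, with $r\in\{2,3,\dots,\infty\}$. Let $\Lambda$ be a compact invariant set and $R=\lim\frac1n\log\max_\Lambda\|Df^n\|$. Assume:*

* **(H1)** *If an ergodic measure on $\Lambda$ has a positive exponent, then all its other exponents, counted with multiplicity, are negative.*
* **(H2)** *$\Lambda$ contains an unstable branch, and contains no free one.*
* **(H3)** *There is $\chi>R/r$ such that $\lambda(p)\ge\chi$ for all saddles whose orbit lies in a fixed neighbourhood of $\Lambda$. Here $R/\infty=0$.*

*Then $\Lambda$ carries an ergodic hyperbolic SRB measure.*

Hypothesis (H1) holds whenever $Df$ does not expand two-dimensional area on $\Lambda$. The figure-eight attractor shows that (H2) cannot be dropped. The example of Hu and Young [HY] shows the same for (H3).

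We do not prove a mixing rate, or that the basins cover almost all of $D$. We also do not address whether growth along the critical orbits of [CP] implies the periodic condition.

### Method

We iterate small curves and rescale them so that they keep bounded geometry. This defines a continuous map on a compact space of curves. If every curve in a suitable compact family could return to the family with little expansion, there would be saddles with small exponent. So some curve has no such return. A connectedness argument then gives exponential shrinking at *every* point of that curve, and its iterates produce the SRB measure. For Theorem A, we exclude free branches by plane topology.

The rescaling follows Yomdin [Yo] and Burguet [Bu], and the space of curves is a real analogue of one used in [BS]. Exponential shrinking is the key property in [PRS, RL]. The final averaging is in the spirit of [ABV].

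## 2. Facts from Pesin theory

We use the following standard facts about a compactly supported invariant measure $\mu$ of a $C^2$ diffeomorphism. A general reference is [BP].

**(P1)** [Ru] For almost every $x$, the set
$$W^u(x)=\{y:\ \limsup\tfrac1n\log d(f^{-n}x,f^{-n}y)<0\}$$
is an injectively immersed manifold whose dimension is the number of positive exponents at $x$. If $\mu$ is hyperbolic, $C>0$ and $a<1$, then the points $y$ with $d(f^{-n}x,f^{-n}y)\le Ca^n$ for all $n\ge0$ lie in a compact disc of $W^u(x)$.

**(P2)** [Ka] Let $\mu$ be ergodic, hyperbolic and non-atomic. Almost every point lies in one of countably many small compact *blocks*. On a block, the local stable and unstable discs vary continuously in the $C^1$ topology. Discs of the same type are disjoint or equal, and discs of opposite types meet transversally at one point. Almost every local stable disc is a $C^1$ limit of discs in stable manifolds of hyperbolic periodic points that have transverse homoclinic points.

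**(P3)** [BP, WS] If $\mu$ is ergodic and hyperbolic, every neighbourhood of its support contains hyperbolic periodic orbits whose exponents are arbitrarily close to those of $\mu$.

**(P4)** [LS, LY] On the set of points with a positive exponent there is a measurable partition $\xi$ such that, almost everywhere, $\xi(x)\subset W^u(x)$ contains a neighbourhood of $x$ in $W^u(x)$. Almost every ergodic component of an SRB measure is SRB.

**Lemma 1.** *Let $\mu$ be ergodic, hyperbolic and non-atomic, with one positive exponent. For almost every $x$, local stable discs of typical points of its block cut $W^u_{\rm loc}(x)$ on both sides of $x$, arbitrarily close to $x$. Consequently, each one-sided neighbourhood of $x$ in $W^u(x)\setminus\{x\}$ meets the stable manifold of a saddle transversally.*

*Proof.* A local stable disc has measure zero, since its iterates shrink and $\mu$ has no atoms. Project $\mu$, restricted to a block, along the stable discs onto one unstable arc. The image has no atoms. So almost every point of the arc, for the image measure, is accumulated from both sides by any given set of full measure.

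The stable discs are disjoint and have codimension one, so they cut all unstable arcs of the block in the same order. This proves the first claim, and (P2) gives the second. ∎

## 3. Proof of Theorem C

### 3.1. A compact space of curves

If $r=\infty$, replace it by a finite $r\ge2$ with $\chi>R/r$. Embed $M$ in a Euclidean space and use the induced metric. Extend $f$ near $\Lambda$ by precomposing with the nearest-point projection onto $M$.

The hypotheses pass to $f^m$, with $R$ and $\chi$ multiplied by $m$. An SRB measure for $f^m$ averages to one for $f$. Replacing $f$ by a large iterate, we may therefore assume that
$$\alpha:=\tfrac1r\log(4L)<\chi,\qquad\text{where } L=\max_\Lambda\|Df\|>1.$$
Put $a=e^{-\alpha}$, so that $2La^r=\frac12$. Fix constants
$$\alpha<\beta_0<\beta<\chi.$$

Consider $C^{r-1}$ curves $\sigma:[-1,1]\to\Lambda$ whose derivative of order $r-1$ is Lipschitz. Write
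$$|\sigma|_j=\|\sigma^{(j)}\|_{L^\infty}\quad(1\le j\le r),\qquad \|\sigma\|=\max_{1\le j<r}|\sigma|_j .$$
In the chain rule for $(f\circ\sigma)^{(j)}$, every term except $Df\cdot\sigma^{(j)}$ is at least quadratic in the derivatives of $\sigma$. Hence there is $\eta>0$ such that
$$\max_{1\le j\le r}|\sigma|_j\le\delta\le\eta\quad\Longrightarrow\quad\max_{1\le j\le r}|f\circ\sigma|_j\le2L\delta. \tag{1}$$

Let $X$ be the set of these curves with $\|\sigma\|\le\eta$ and $|\sigma|_r\le\eta$, with the $C^{r-1}$ topology. It is a compact metric space. It includes constant curves and curves that are not immersed.

For $\sigma\in X$, define
$$\kappa(\sigma)=\max\{s\in(0,a]:\ \|f\circ\sigma(s\,\cdot)\|\le\eta\},\qquad (T\sigma)(u)=f\big(\sigma(\kappa(\sigma)u)\big).$$
By (1), $\kappa\ge\kappa_*:=\min(a,1/(2L))$ and $|T\sigma|_r\le\eta/2$. Thus $T$ maps $X$ into $X$.

The function $F(\sigma,s)=\|f\circ\sigma(s\,\cdot)\|$ is continuous, so $\kappa$ is upper semicontinuous. Also $F(\sigma,ts)\le tF(\sigma,s)$ for $0<t\le1$. Hence $F(\sigma,s)<\eta$ for $s<\kappa(\sigma)$, which gives lower semicontinuity. So $\kappa$ and $T$ are continuous.

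With $\kappa_n(\sigma)=\prod_{i=0}^{n-1}\kappa(T^i\sigma)$, we have
$$T^n\sigma(u)=f^n\big(\sigma(\kappa_n(\sigma)u)\big),\qquad \kappa_*^n\le\kappa_n\le a^n, \tag{2}$$
$$\kappa(\sigma)<a\quad\Longrightarrow\quad\|T\sigma\|=\eta. \tag{3}$$
Let $X_\infty=\bigcap_nT^n(X)$. By (2),
$$|f^{-n}\circ\sigma|_1\le\eta a^n\qquad(\sigma\in X_\infty,\ n\ge0). \tag{4}$$

**Lemma 2.** *If $\sigma\in X_\infty$ is not constant, then $\sigma'(u)\ne0$ for all small $u\neq0$.*

*Proof.* Call a curve *flat* if its derivatives of orders $1,\dots,r-1$ vanish at $0$. If $\sigma$ is not flat, the claim follows from Taylor's formula.

Suppose $\sigma$ is flat, and write $\sigma=T^n\tau$. Since $f$ is a diffeomorphism, $\tau,T\tau,\dots,T^n\tau$ are all flat. A flat curve $\zeta$ satisfies $\|\zeta\|\le|\zeta|_r$, so (1) gives $|T\zeta|_r\le\frac12|\zeta|_r$. Thus $\|\sigma\|\le|\sigma|_r\le2^{-n}\eta$ for every $n$, and $\sigma$ is constant. ∎

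### 3.2. Fast rescaling forces transverse intersections

Call $u\in(-1,1)$ a *hit* of $\sigma\in X$ if, for some saddle $q$,
$$\sigma(u)\in W^s(q)\quad\text{and}\quad\sigma'(u)\notin T_{\sigma(u)}W^s(q).$$
Then $q\in\Lambda$, and (H3) gives
$$\lim\tfrac1n\log|(f^n\circ\sigma)'(u)|=\lambda(q)\ge\chi. \tag{5}$$
Hits are preserved by $f^{\pm1}$ and persist under $C^1$-small changes of the curve. Therefore
$$\mathcal O=\{\sigma\in X:\ \sigma\text{ has a hit in }(-1,0)\text{ and a hit in }(0,1)\}$$
is open.

**Lemma 3.** *For every $T$-invariant probability $\nu$, almost every curve is constant or belongs to $\mathcal O$.*

*Proof.* We may assume that $\nu$ is ergodic. It is carried by $X_\infty$, and its image $\mu$ under $\sigma\mapsto\sigma(0)$ is ergodic for $f$.

Let $\sigma$ be a typical nonconstant curve and $x=\sigma(0)$. By (4), $\sigma$ lies in $W^u(x)$. By (P1) and (H1), $\mu$ is hyperbolic with one positive exponent, and $\sigma$ lies in a compact arc of $W^u(x)$. By Lemma 2, for small $\delta$, the curve $\sigma$ maps each of $(-\delta,0)$ and $(0,\delta)$ diffeomorphically onto a one-sided neighbourhood of $x$ in $W^u(x)\setminus\{x\}$.

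If $\mu$ is non-atomic, Lemma 1 gives a hit in each of the two intervals.

Otherwise $x$ is a saddle, and each of the two images is an initial segment of an unstable branch. By invariance this branch lies in $\Lambda$, so it is not free. The backward iterates of a transverse intersection give a hit in the segment. ∎

**Lemma 4.** *There are a compact set $\mathcal K\subset\mathcal O$ and $c\in(0,1]$ such that*
$$T^i\sigma\notin\mathcal K\ \text{ for }0\le i<n\quad\Longrightarrow\quad\kappa_n(\sigma)\ge c\,e^{-\beta_0n}.$$

*Proof.* Otherwise the statement fails, for every $j\ge1$, with $\mathcal K_j=\{\sigma:d(\sigma,X\setminus\mathcal O)\ge1/j\}$ and $c=\kappa_*^{\,j}$. The offending orbit segments have length greater than $j$, by (2).

A limit $\nu$ of their empirical measures is invariant, is carried by $X\setminus\mathcal O$, and satisfies $\int\log\kappa\,d\nu\le-\beta_0$. By Lemma 3 it is carried by constant curves. On these $\log\kappa=-\alpha>-\beta_0$, a contradiction. ∎

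### 3.3. A curve with no cheap return

Let $I=[-\frac12,\frac12]$. Let $\mathcal U$ be the set of $\sigma\in X$ that have nowhere vanishing derivative and a hit in the interior of $I$. It is open, and it is nonempty by (H2).

Restricting a curve of $\mathcal K$ to a small interval centred at a hit, and reparametrizing affinely, gives a curve of $\mathcal U$. By compactness of $\mathcal K$, there are a nonempty open set $\mathcal V$ with $\overline{\mathcal V}\subset\mathcal U$ and a finite nonempty set $\Theta$ of increasing affine maps $[-1,1]\to[-1,1]$ such that
$$\text{for every }\sigma\in\mathcal K\text{ there is }\theta\in\Theta\text{ with }\sigma\circ\theta\in\mathcal V. \tag{6}$$
Let $c_1>0$ be the least slope of a map in $\Theta$.

For $\sigma\in X$ and $t\in I$, define $\sigma_t\in X$ by $\sigma_t(u)=\sigma(t+u/2)$. A *cheap return* of $\sigma$ is a triple $(n,t,\theta)$, with $n\ge1$, $t\in I$ and $\theta\in\Theta$, such that
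$$(T^n\sigma_t)\circ\theta\in\mathcal V\qquad\text{and}\qquad\tfrac12\kappa_n(\sigma_t)\,\theta'>e^{-\beta n}.$$
The returning curve then equals $f^n\circ\sigma\circ\phi$, where $\phi:[-1,1]\to[-1,1]$ is affine with slope in $[e^{-\beta n},e^{-\alpha n}]$.

**Lemma 5.** *Some $\gamma\in\overline{\mathcal V}$ has no cheap return.*

*Proof.* Suppose that every curve of $\overline{\mathcal V}$ has one. For a fixed triple, being a cheap return is an open condition on $\sigma$. By compactness, the return times can be chosen bounded.

Concatenating returns gives curves
$$\sigma^k=f^{n_k}\circ\sigma^0\circ\phi_1\circ\dots\circ\phi_k\in\overline{\mathcal V},\qquad 0=n_0<n_1<\cdots,$$
where the gaps $m_k=n_k-n_{k-1}$ are bounded and $e^{-\beta m_k}\le\phi_k'\le e^{-\alpha m_k}$.

Let $u$ be the common point of the nested intervals $\phi_1\circ\dots\circ\phi_k([-1,1])$, and put $w_n=(f^n\circ\sigma^0)'(u)$. The speeds of curves in $\overline{\mathcal V}$ are bounded above and away from zero. Hence so are the numbers $|w_{n_k}|\,\phi_1'\cdots\phi_k'$. Since the gaps are bounded, there is $C$ with
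$$C^{-1}e^{\alpha j}\le\frac{|w_{n+j}|}{|w_n|}\le Ce^{\beta j}\qquad(n,j\ge0).$$

Passing to limits, every point of the $\omega$-limit set of $\sigma^0(u)$ has a unit vector $w$ with $C^{-1}e^{\alpha j}\le|Df^jw|\le Ce^{\beta j}$ for all $j\ge0$. An ergodic measure on this set therefore has an exponent in $[\alpha,\beta]$. By (H1) the measure is hyperbolic, and this is its only positive exponent. By (P3) there are saddle orbits arbitrarily near $\Lambda$ with exponent less than $\chi$. This contradicts (H3). ∎

### 3.4. Exponential shrinking at every point

Fix $\gamma$ as in Lemma 5, and put $\rho_n(t)=\frac12\kappa_n(\gamma_t)$ for $t\in I$. These functions are continuous, tend to zero, and satisfy
$$T^n\gamma_t(u)=f^n\big(\gamma(t+\rho_n(t)u)\big),\qquad\rho_n(t)\,|(f^n\circ\gamma)'(t)|\le\eta. \tag{7}$$
Since $\gamma$ has no cheap return, (6) gives
$$n\ge1,\ \ T^n\gamma_t\in\mathcal K\quad\Longrightarrow\quad\rho_n(t)\le c_1^{-1}e^{-\beta n}. \tag{8}$$

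**Lemma 6.** *With $C_0=(cc_1)^{-1}$, we have $\rho_n(t)\le C_0e^{-\beta n}$ for all $t\in I$ and all $n\ge1$.*

*Proof.* Let $Z$ be the set of $t\in I$ for which the inequality fails for some $n$. It is open in $I$.

*The set $Z$ contains no hit of $\gamma$.* Suppose that $\rho_n(t)>C_0e^{-\beta n}$. If $k\ge n$ were the first time with $T^k\gamma_t\in\mathcal K$, Lemma 4 would give
$$\rho_k(t)\ge c\,e^{-\beta_0(k-n)}\rho_n(t)>c_1^{-1}e^{-\beta k},$$
contrary to (8). So there is no such time, and the displayed bound holds for all $k\ge n$. By (7), the upper exponent of $\gamma'(t)$ is at most $\beta<\chi$. By (5), $t$ is not a hit.

*Hits accumulate from both sides on every $t\in I\setminus Z$.* Since $\beta_0<\beta$, Lemma 4 forces $T^n\gamma_t\in\mathcal K\subset\mathcal O$ for infinitely many $n$. For these $n$, the curve $\gamma$ has hits in both $(t-\rho_n(t),t)$ and $(t,t+\rho_n(t))$.

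Since $\gamma\in\mathcal U$ has a hit in $I$, we have $Z\ne I$. If $Z$ were nonempty, one of its components would have an endpoint in $I\setminus Z$. That component would contain hits, which is impossible. ∎

### 3.5. Construction of the measure

Let $\mathcal S=\{\sigma\in X:\|\sigma\|=\eta\}$, a compact set of nonconstant curves. Let $E_k=\{t\in I:T^k\gamma_t\in\mathcal S\}$.

If $t$ belongs to exactly $s$ of the sets $E_1,\dots,E_n$, then (3) gives $2\rho_n(t)\ge e^{-\alpha n}\kappa_*^{\,s}$. By Lemma 6, there is $\tau>0$ such that $s\ge\tau n$ for all large $n$, uniformly in $t$. Hence
$$\sum_{k=1}^n\operatorname{Leb}(E_k)\ge\tau n .$$

By the Vitali covering lemma, there is a finite set $F_k\subset E_k$ such that the intervals $(t-\rho_k(t),t+\rho_k(t))$, for $t\in F_k$, are disjoint and $6\sum_{t\in F_k}\rho_k(t)\ge\operatorname{Leb}(E_k)$. With $\operatorname{Leb}$ denoting length on $[-1,1]$, define
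$$P_n=\frac1n\sum_{k=1}^n\sum_{t\in F_k}\rho_k(t)\,\delta_{T^k\gamma_t},\qquad\mu_n=\frac1n\sum_{k=1}^n(f^k\circ\gamma)_*\operatorname{Leb}.$$
The measure $P_n$ is carried by $\mathcal S$ and has mass between $\tau/6$ and $1$. It gives mass at most $j/n$ to $X\setminus T^j(X)$. By (7) and disjointness,
$$\mu_n\ge\int\sigma_*\operatorname{Leb}\,dP_n(\sigma).$$

Take weak limits along a subsequence. We obtain a finite $f$-invariant measure $\mu$ on $\Lambda$ and a nonzero measure $P$ on $\mathcal S\cap X_\infty$ with
$$\mu\ \ge\ \mu':=\int\sigma_*\big(\operatorname{Leb}|_{\{\sigma'\ne0\}}\big)\,dP(\sigma)\ \neq\ 0 .$$

By (4), each $\sigma\in X_\infty$ lies in $W^u(x)$ for each of its points $x$. By (P1) and (H1), $\mu'$ is therefore carried by the invariant set $Y$ of $\mu$-typical points whose unstable manifold is a curve. Moreover, $\mu'$ vanishes on any Borel subset of $Y$ that meets each unstable manifold in a set of length zero.

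Take $\xi$ as in (P4), with conditional measures $\mu^\xi_x$. Let $N$ be the set of typical $x\in Y$ at which
$$\limsup_{\varepsilon\to0}\ \varepsilon^{-1}\mu_x^\xi\big(B^u(x,\varepsilon)\big)=\infty,$$
where $B^u$ denotes a ball in $W^u(x)$. By Lebesgue differentiation, $N$ meets each atom of $\xi$ in a set of length zero, and the conditional measures are absolutely continuous off $N$.

Typical atoms have nonempty interior in their leaf, so each leaf contains only countably many of them. Thus $\mu'(N)=0$, and so $\mu(Y\setminus N)>0$.

The conditional measures for $\xi$ and $f^{-1}\xi$ are proportional near almost every point, so $N$ is invariant modulo a null set. The normalized restriction of $\mu$ to $Y\setminus N$ is therefore an SRB measure. By (P4) it has an ergodic SRB component, which is hyperbolic by (H1). This proves Theorem C. ∎

## 4. Crossings on surfaces

In this section $f$ is a $C^\infty$ surface diffeomorphism.

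Let $q$ be a saddle, and let $h$ be a positive iterate of $f$ that fixes $q$ with positive eigenvalues. By the Hartman–Grobman theorem, there is a topological chart at $q$ in which $h(x,y)=(2x,y/2)$ near $[-2,2]^2$. We call $B=[-1,1]^2$ the *box* of $q$.

A path *crosses* $W^s(q)$ if one of its forward $h$-iterates has a subpath in $B$ on which $x$ takes both signs. All sufficiently late iterates then contain subpaths that join the vertical sides of $B$ and lie as close as we like to the horizontal axis. A path that passes from one side of a compact arc of $W^s(q)$ to the other, within a thin neighbourhood of that arc, crosses $W^s(q)$.

Part (a) of the next lemma uses the rectangle and Sard arguments of [RRTU, BCS1]. Part (b) is the argument of [BW].

**Lemma 7.** *Let $\Gamma$ be an unstable branch of a saddle $p$, with $\Lambda_\Gamma$ compact.*

*(a) If $\Lambda_\Gamma$ carries a non-atomic ergodic measure with one positive and one negative exponent, then $\Gamma$ is not free.*

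*(b) If a path in $\Gamma$ crosses $W^s(p)$, then $\Lambda_\Gamma$ carries such a measure.*

*Proof.* (a) Apply Lemma 1 to $f$ and to $f^{-1}$. A typical point lies inside a small rectangle, disjoint from the orbit of $p$, that is bounded by two stable and two unstable arcs of typical points. The unstable sides miss the orbit of $\Gamma$, because typical points are not backward asymptotic to a periodic orbit. By (P2), we may replace the stable sides by arcs of stable manifolds of saddles that have transverse homoclinic points.

Some iterate of $\Gamma$ has points both inside and outside the rectangle. It therefore crosses $W^s(q)$ for one of these saddles $q$.

The point $q$ belongs to a horseshoe $H$. We use two standard facts [PT, Chapter 4 and Appendix 1]:

* The local stable manifolds of $H$ are integral curves of a $C^1$ line field.
* The set $H\cap W^u_{\rm loc}(q)$ has positive Hausdorff dimension in every neighbourhood of $q$.

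Let $\varphi$ be a $C^1$ submersion near $q$ that is constant on the integral curves, with $\varphi(q)=0$. Let $C=\varphi(H\cap W^u_{\rm loc}(q))$. An iterate of $\Gamma$ contains a smooth arc $\zeta$ near $q$ on which $\varphi$ takes both signs. Thus the set $E=(\varphi\circ\zeta)^{-1}(C)$ has an image of positive dimension under $\varphi\circ\zeta$.

Suppose that $\zeta$ is tangent to the stable leaf at every $t\in E$.

At a tangency of finite order $k$, choose smooth coordinates in which the leaf is the horizontal axis. The arc has height comparable to $|x|^k$ and slope comparable to $|x|^{k-1}$. Along the arc, the line field has slope $O(|x|^k)$. So the tangency is isolated in $E$, and there are only countably many of this kind.

At a tangency $t$ of infinite order, $|\varphi\zeta(t')-\varphi\zeta(t)|=O(|t'-t|^k)$ for every $k$. Split these parameters into countably many sets according to the implied constant. This shows that their image has dimension at most $1/k$ for every $k$.

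Hence $\varphi\zeta(E)$ has dimension zero, a contradiction. So $\zeta$ meets a local stable manifold of $H$ transversally. Since saddles are dense in $H$, the branch $\Gamma$ is not free.

(b) Work in the box of $p$. Taking backward iterates of the crossing path, we find two disjoint compact segments $J_1,J_2\subset\Gamma$ of the horizontal axis that both cross $W^s(p)$. After shrinking them, there are $n_0$ and $\delta>0$ such that each $h^{n_0}(J_i)$ lies in $\operatorname{int}B$ and joins $\{x<-\delta\}$ to $\{x>\delta\}$. For small $\varepsilon$, the same holds for every path that joins the vertical sides of the rectangle $J_i\times[-\varepsilon,\varepsilon]$ within that rectangle.

Call a path *full* if it joins the vertical sides of $B$ within $B\cap\{|y|\le\varepsilon\}$. For some fixed $n$, every full path has a subpath in each of the two rectangles whose $h^n$-image is full.

Since $\Gamma$ contains a full path, every finite $h^n$-itinerary through the two rectangles is realized by a point of $\Gamma$. So $f|_{\Lambda_\Gamma}$ has positive topological entropy. The variational principle and Ruelle's inequality give the required measure. ∎

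## 5. Excluding free branches in the disc

Let $f$ and $D$ be as in Theorem A, and put $\mathcal A=\bigcap_{n\ge0}f^n(D)$. This set contains the unstable manifolds of all saddles in $D$. It has zero area and connected complement. Hence no compact subset of $\mathcal A$ separates the plane.

By Janiszewski's theorem, two plane continua with disconnected intersection have a union that separates the plane. Therefore:

**(T)** *The intersection of two continua in $\mathcal A$ is connected.*

We also use two classical theorems about an orientation-preserving homeomorphism $g$ of the plane.

* **Cartwright–Littlewood** [CL]. Every invariant non-separating continuum contains a fixed point.
* **Brouwer** (see [Fr]). If $g$ has no fixed point and $O$ is an open disc with $g(O)\cap O=\emptyset$, then $g^n(O)\cap O=\emptyset$ for all $n\ge1$.

**Proposition 8.** *Let $\Gamma\subset\mathcal A$ be an unstable branch. If every periodic point of $\Lambda_\Gamma$ satisfies $\lambda(p)\ge\chi>0$, then $\Gamma$ is not free.*

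*Proof.* By area contraction, all periodic points of $\Lambda_\Gamma$ are saddles, and every ergodic measure has a negative exponent. Suppose that $\Gamma$ is free. Lemma 7(a) then gives:

**(∗)** *Every ergodic measure on $\Lambda_\Gamma$ with a positive exponent is periodic.*

Let $\mathcal F$ be the family of continua in $\overline\Gamma$ that have more than one point and are invariant under some iterate of $f$. It contains $\overline\Gamma$. By Cartwright–Littlewood, each member contains a periodic point. Below, "branch" means stable or unstable branch.

**Step 1. If $K\in\mathcal F$ and $q\in K$ is periodic, then $K$ contains a branch of $q$.**

Choose $h$ that preserves $K$, and a box $B$ of $q$. The component $C$ of $q$ in $K\cap B$ has more than one point. If $C\subset\{x=0\}$, it contains an initial segment of a stable branch.

Otherwise, for large $n$, the component $C_n$ of $q$ in $C\cap\{|x|\le2^{-n}\}$ meets $\{|x|=2^{-n}\}$. Then $h^n(C_n)\subset K$ joins $q$ to a vertical side of $B$ within $\{|y|\le2^{-n}\}$. In the limit, $K$ contains an initial segment of an unstable branch.

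In both cases, invariance gives the whole branch.

**Step 2. There is $K\in\mathcal F$ such that every branch in $K$ accumulates on all of $K$.**

For a branch $\Delta\subset\overline\Gamma$, let $\omega(\Delta)$ be the intersection of the closures of its tails. This is a continuum invariant under an iterate of $f$.

Suppose that $\omega(\Delta)$ is a single point $z$, necessarily a saddle, and that $\Delta$ is unstable. A tail of $\Delta$ is forward invariant under an iterate and lies in the box of $z$. It is therefore an initial segment of a stable branch of $z$, and $\Delta$ is a saddle connection. The stable case is symmetric. Since there are no saddle connections, $\omega(\Delta)\in\mathcal F$.

It now suffices to find a minimal element of $\mathcal F$. We check the hypothesis of Zorn's lemma. Given a chain, choose a decreasing sequence $K_i$ in it with the same intersection. Choose periodic points $q_i\in K_i$, and let $\mu$ be a limit of their orbit measures.

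The average top exponent $\inf_n\frac1n\int\log\|Df^n\|\,d\mu$ is upper semicontinuous in $\mu$, so it is at least $\chi$. By (∗), the support of $\mu$ contains a periodic orbit.

This support lies in the orbit of each $K_i$, which is a finite union of compact sets. So each $K_i$ meets the periodic orbit. By Step 1, each $K_i$ contains one of the finitely many branches of that orbit. Being nested, the $K_i$ contain a common branch. Its closure is a lower bound in $\mathcal F$.

Fix a minimal $K\in\mathcal F$. Then
$$\omega(\Delta)=K\quad\text{for every branch }\Delta\subset K. \tag{9}$$

**Step 3. Some periodic point $q\in K$ is inaccessible: no arc ending at $q$ meets $K$ only at $q$.**

We adapt the covering argument of Brown [Br]. Suppose that all periodic points of $K$ are accessible. Take a branch $\Delta\subset K$. Let $g$ be an orientation-preserving power of $f$, positive or negative, that preserves $\Delta$ and moves its points away from its base point.

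The fixed points of $g$ in $K$ are hyperbolic, hence isolated and finite in number. Choose disjoint access arcs to them. As $K$ is non-separating, it has arbitrarily small neighbourhoods that are Jordan domains. Choose one, $\Omega$, that contains no other fixed point of $g$ and contains none of the access arcs entirely.

Slit $\Omega$ along each access arc, from the fixed point to the first point on $\partial\Omega$. The resulting open set has connected complement in the sphere, contains $\Delta$, and contains no fixed point. Its component $V$ containing $\Delta$ is simply connected.

Let $W$ be the component of $\mathbb R^2\setminus\operatorname{Fix}(g)$ containing $V$. It is $g$-invariant, and its universal cover is a plane. Take a continuous section $s$ of this cover over $V$. Since $\Delta$ is path connected, $g$ has a lift $\tilde g$ with $\tilde g\circ s=s\circ g$ on $\Delta$. The lift preserves orientation and has no fixed point.

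Fix $z\in\Delta$. By (9), $z=\lim g^{n_j}(y_j)$ with $n_j\to\infty$, where the $y_j$ lie in the arc $[z,g(z)]$ of $\Delta$ and converge to a point $y$. If $y=g(z)$, replace $y_j$ by $g^{-1}(y_j)$, $y$ by $z$, and $n_j$ by $n_j+1$.

The possibly degenerate arc $[z,y]$ of $\Delta$ is now disjoint from its $g$-image. So $s([z,y])$ has an open disc neighbourhood $O$ with $\tilde g(O)\cap O=\emptyset$. For large $j$, both $s(y_j)$ and $\tilde g^{n_j}(s(y_j))=s(g^{n_j}y_j)$ lie in $O$. This contradicts Brouwer's theorem.

**Step 4. Conclusion.**

Let $q$ be inaccessible. Then $K$ meets all four branches of $q$. It also meets all four open quadrants of the box, arbitrarily near $q$.

If a branch of $q$ lies in $\mathcal A$, then (T) shows that $K$ contains an initial segment of it, hence all of it. In particular, the unstable branch $\Delta$ containing the positive horizontal axis lies in $K$. By (9) it is dense in $K$.

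*Case 1: neither stable branch of $q$ lies in $\mathcal A$.* Each stable branch is invariant under an iterate of $f$, so neither lies in $D$. An arc of $W^s(q)$ through $q$ therefore cuts $D$ in two. The set $K$ meets both sides, and hence so does $\Delta$. Thus a path in $\Delta$ crosses $W^s(q)$. Lemma 7(b) now contradicts (∗).

*Case 2: a stable branch $S$ of $q$ lies in $\mathcal A$.* Then $S$ is also dense in $K$. We may assume that it contains the positive vertical axis. By (T), $S\cap\Delta=\emptyset$. We finish with an argument of Oliveira [Ol]. In the box, let
$$Q=\{(x,y):\ 0<x\le1,\ 0<y\le1,\ xy\le\tfrac18\}.$$
Both $\Delta$ and $S$ meet $Q$. The set $\overline Q\setminus Q$ consists of $q$ and initial segments of these two disjoint branches. So, starting from $q$, the branches $\Delta$ and $S$ have first points $z_u$ and $z_s$ in $Q$.

Since $h^{-1}(z_u)\notin Q$, the point $z_u$ has $y>\frac12$ and $x<\frac14$. Likewise $z_s$ has $x>\frac12$ and $y<\frac14$.

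Close up the arc of $\Delta$ from $q$ to $z_u$ with the straight segment back to $q$. Do the same with the arc of $S$ from $q$ to $z_s$. Both segments lie in $Q\cup\{q\}$, so we obtain two Jordan curves that meet only at $q$. Around $q$, the four half-arcs occur in the order
$$\Delta,\quad[q,z_s],\quad[q,z_u],\quad S.$$
Thus the two curves cross at their only common point. This contradicts the Jordan curve theorem. ∎

**Proof of Theorem A.** For part 2, let $\chi>0$ be a lower bound for $\lambda(p)$ over the periodic points of $D$ that are not sinks. If $\Gamma$ meets the basin of no sink, then $\Lambda_\Gamma$ contains no sink. Proposition 8 then applies to every unstable branch in $\Lambda_\Gamma$, so $\Lambda_\Gamma$ satisfies (H2). Area contraction gives (H1), and (H3) holds with the neighbourhood $\operatorname{int}D$. Theorem C gives the measure.

For part 1, Brouwer's fixed point theorem gives a fixed point in $D$. It is a saddle, and there are no sinks in $D$. Apply part 2 to one of its unstable branches. ∎

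## References

[ABV] J. Alves, C. Bonatti, M. Viana, SRB measures for partially hyperbolic systems whose central direction is mostly expanding, *Invent. Math.* 140 (2000).

[BC] M. Benedicks, L. Carleson, The dynamics of the Hénon map, *Ann. of Math.* 133 (1991).

[BCS1] J. Buzzi, S. Crovisier, O. Sarig, Measures of maximal entropy for surface diffeomorphisms, *Ann. of Math.* 195 (2022).

[BCS2] J. Buzzi, S. Crovisier, O. Sarig, Continuity properties of Lyapunov exponents for surface diffeomorphisms, *Invent. Math.* 230 (2022).

[BCS3] J. Buzzi, S. Crovisier, O. Sarig, Another proof of Burguet's existence theorem for SRB measures of $C^\infty$ surface diffeomorphisms, arXiv:2201.03165.

[Be] P. Berger, Properties of the maximal entropy measure and geometry of Hénon attractors, arXiv:1202.2822.

[BO] S. Ben Ovadia, Hyperbolic SRB measures and the leaf condition, *Comm. Math. Phys.* 387 (2021).

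[BOB] S. Ben Ovadia, D. Burguet, Generalized $u$-Gibbs measures for $C^\infty$ diffeomorphisms, arXiv:2506.18238.

[BP] L. Barreira, Ya. Pesin, *Nonuniform Hyperbolicity*, Cambridge Univ. Press, 2007.

[Br] M. Brown, A short short proof of the Cartwright–Littlewood theorem, *Proc. AMS* 65 (1977).

[BS] E. Bedford, J. Smillie, Polynomial diffeomorphisms of $\mathbb C^2$. VIII: Quasi-expansion, *Amer. J. Math.* 124 (2002).

[Bu] D. Burguet, SRB measures for $C^\infty$ surface diffeomorphisms, *Invent. Math.* 235 (2024).

[BW] K. Burns, H. Weiss, A geometric criterion for positive topological entropy, *Comm. Math. Phys.* 172 (1995).

[BY] M. Benedicks, L.-S. Young, Sinai–Bowen–Ruelle measures for certain Hénon maps, *Invent. Math.* 112 (1993).

[CL] M. Cartwright, J. Littlewood, Some fixed point theorems, *Ann. of Math.* 54 (1951).

[CLP] V. Climenhaga, S. Luzzatto, Ya. Pesin, SRB measures and Young towers for surface diffeomorphisms, *Ann. Henri Poincaré* 23 (2022).

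[CP] S. Crovisier, E. Pujals, Critical set for surface diffeomorphisms revisited, arXiv:2601.08208.

[Fr] J. Franks, Generalizations of the Poincaré–Birkhoff theorem, *Ann. of Math.* 128 (1988).

[He] M. Hénon, A two-dimensional mapping with a strange attractor, *Comm. Math. Phys.* 50 (1976).

[HY] H. Hu, L.-S. Young, Nonexistence of SBR measures for some diffeomorphisms that are "almost Anosov", *Ergodic Theory Dynam. Systems* 15 (1995).

[Ka] A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, *Publ. Math. IHÉS* 51 (1980).

[LS] F. Ledrappier, J.-M. Strelcyn, A proof of the estimation from below in Pesin's entropy formula, *Ergodic Theory Dynam. Systems* 2 (1982).

[LY] F. Ledrappier, L.-S. Young, The metric entropy of diffeomorphisms I, *Ann. of Math.* 122 (1985).

[NS] T. Nowicki, D. Sands, Non-uniform hyperbolicity and universal bounds for S-unimodal maps, *Invent. Math.* 132 (1998).

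[Ol] F. Oliveira, On the generic existence of homoclinic points, *Ergodic Theory Dynam. Systems* 7 (1987).

[PRS] F. Przytycki, J. Rivera-Letelier, S. Smirnov, Equivalence and topological invariance of conditions for non-uniform hyperbolicity in the iteration of rational maps, *Invent. Math.* 151 (2003).

[PS] C. Pugh, M. Shub, Ergodic attractors, *Trans. AMS* 312 (1989).

[PT] J. Palis, F. Takens, *Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations*, Cambridge Univ. Press, 1993.

[RL] J. Rivera-Letelier, Asymptotic expansion of smooth interval maps, arXiv:1204.3071.

[RRTU] F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi, R. Ures, Uniqueness of SRB measures for transitive diffeomorphisms on surfaces, *Comm. Math. Phys.* 306 (2011).

[Ru] D. Ruelle, Ergodic theory of differentiable dynamical systems, *Publ. Math. IHÉS* 50 (1979).

[Us] S. Ushiki, Sur les liaisons-cols des systèmes dynamiques analytiques, *C. R. Acad. Sci. Paris* 291 (1980).

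[WS] Z. Wang, W. Sun, Lyapunov exponents of hyperbolic measures and hyperbolic periodic orbits, *Trans. AMS* 362 (2010).

[WY] Q. Wang, L.-S. Young, Strange attractors with one direction of instability, *Comm. Math. Phys.* 218 (2001).

[Yo] Y. Yomdin, Volume growth and entropy, *Israel J. Math.* 57 (1987).
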